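# Rough differential equations in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a pathwise solution theory for the nonlinear hyperbolic system $\partial_s\partial_tu=\sigma(u)\,\partial_s\partial_tX$, where $X$ has Hölder regularity $\alpha>1/3$ in each variable. The solution is a locally Lipschitz function of explicit polynomials in $X$ of degree at most three. The theory covers the fractional Brownian sheet for all $H_1,H_2>1/3$, a problem left open by Chouk and Gubinelli. It also gives pathwise well-posedness of the one-dimensional wave equation with nonlinear multiplicative space-time white noise.

## 1. Introduction

We study the equation

$$u(s,t)=\phi(s,t)+\sum_{i=1}^d\int_0^s\!\!\int_0^t\sigma_i(u)\,dX^i,\qquad (s,t)\in[0,1]^2. \tag{1}$$

Here $u$ takes values in $\mathbb R^n$, and $\phi(s,t)=\phi_1(s)+\phi_2(t)$ with $\phi_1(0)=0$. This is the two-parameter analogue of the equation solved by Lyons' theory of rough paths [Ly]. It is also the one-dimensional wave equation in null coordinates.

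### Previous results

* For white noise, (1) is solved by martingale methods [Ca, Wa], and Hajek [Haj] developed a Stratonovich calculus for it. These constructions are not pathwise.
* Quer-Sardanyons and Tindel [QT] and Harang [Har] solved it pathwise when both Hölder exponents exceed $1/2$. See [CDST] for a linear wave equation with noise of Young type in time.
* For exponents above $1/3$, Chouk and Gubinelli [CG] and Chouk and Tindel [CT] constructed integrals of the form $\iint\varphi(X)\,dX$. Solving the equation was the stated motivation of [CG], and it was left open there. The paper [CT] also notes the lack of convenient Riemann sums. Hakiki and Tindel [HT] recently obtained a change of variables formula with corrected Riemann sums when one exponent exceeds $1/2$.
* Chapouto, Li and Oh [CLO] recently proved the first pathwise well-posedness theorem for a wave equation with multiplicative noise that is white in time. Their noise coefficient is linear. In one dimension they reach $\langle\partial_x\rangle^{-\varepsilon}\xi$ for every $\varepsilon>0$, but not the space-time white noise $\xi$ itself.
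* Bi-parameter paracontrolled analysis is used in [BLS] for wave maps, where the randomness comes from one-parameter initial data.

### Admissible sheets

Fix $\alpha\in(1/3,1/2)$. Let $\mathcal D_p$ be the set of dyadic subintervals of $[0,1]$ of length $2^{-p}$. An interval $K$ has left endpoint $\underline K$, left half $K^-$ and right half $K^+$. We write $f[K]$ for the increment of a path and $X[I\times J]$ for a rectangular increment. All paths are continuous.

A *sheet* is a continuous map $X:[0,1]^2\to\mathbb R^d$ vanishing on the axes. Its increment $\Delta_I^1X$ in the variable $s$ is a path in $t$. Its increment $\Delta^2_JX$ in the variable $t$ is a path in $s$.

A *link* is a pair $e=(I,p)$, with $I$ dyadic and $|I|\ge2^{-p}$. We identify it with the set of $K\in\mathcal D_p$ contained in $I$, and put

$$h_e=2^{-p},\qquad N_e=|I|/h_e,\qquad w(e)=h_e^{2\alpha}N_e^{1/2},$$

$$a_K(f,g)=f[K^-]g[K^+]-f[K^+]g[K^-],\qquad a_e=\sum_{K\in e}a_K .$$

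If $z$ is a path in one of the two variables, we compute $a_e(z,X^i)$ in that variable. The result is a path in the other variable. A *chain* with dyadic start $I$ and links $e_1,\dots,e_k$ is a path $z_k$ obtained from the recursion

$$z_0=\Delta_I^\nu X^{i_0}\quad(\nu=1\text{ or }2),\qquad z_j=a_{e_j}(z_{j-1},X^{i_j}).$$

The *double area* is

$$A_{e,e'}(X^j,X^i)=\sum_{K\in e}\Big(a_{e'}(\Delta^1_{K^-}X^j,\Delta^1_{K^+}X^i)-a_{e'}(\Delta^1_{K^+}X^j,\Delta^1_{K^-}X^i)\Big).$$

Let $\Pi_\alpha(X)$ be the family of all the numbers

$$\frac{z_k[J]}{|I|^\alpha\,w(e_1)\cdots w(e_k)\,|J|^\alpha}\quad(k=0,1,2,\ J\text{ dyadic}),\qquad \frac{A_{e,e'}(X^j,X^i)}{w(e)w(e')}.$$

We call these numbers *entries*. Each is a homogeneous polynomial of degree 1, 2 or 3 in finitely many values of $X$. Set

$$\|X\|_\alpha=\sup|\text{entry}|^{1/\text{degree}},\qquad \varrho_\alpha(X,\tilde X)=\|\Pi_\alpha(X)-\Pi_\alpha(\tilde X)\|_{\ell^\infty}.$$

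A sheet is *admissible*, written $X\in\mathscr R^\alpha$, if $\|X\|_\alpha<\infty$. The entries with $k=0$ express rectangular Hölder continuity. The others ask for square-root cancellation in sums of areas.

### Results

Let $\mathcal C^\alpha_T=C^\alpha([0,T];C^\alpha[0,1])$, $\|\phi\|=\|\phi_1\|_{C^{2\alpha}}+\|\phi_2\|_{C^{2\alpha}}$, and $\kappa=2\alpha-2/3>0$.

**Theorem 1.** *Let $\sigma\in C^6$ and $M,M'>0$. There are $T\in(0,1]$ and $C<\infty$ such that the following hold for all data with $\|X\|_\alpha\le M$ and $\|\phi\|\le M'$.*

*(a) Equation (1) has a unique solution on $[0,T]\times[0,1]$, in the sense of Definition 5.1.*

*(b) For two such data, $\|u-\tilde u\|_{\mathcal C_T^\alpha}\le C\big(\varrho_\alpha(X,\tilde X)+\|\phi-\tilde\phi\|\big)$.*

*(c) For a dyadic rectangle $I\times J\subset[0,T]\times[0,1]$, let*

$$S_{p,q}=\sum_i\sum_{K\in(I,p)}\sum_{L\in(J,q)}\overline{\sigma_i(u)}_{K\times L}\;X^i[K\times L],$$

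*where the bar is the average over the four corners. Then $|u[I\times J]-S_{p,q}|\le C2^{-\kappa\min(p,q)}$. If $\partial_s\partial_tX$ is bounded, $u$ is the classical solution.*

*(d) One can take $T=1$ if $\sigma$ is affine, or if $M$ is small in terms of $\alpha,\sigma,M'$.*

Let $X^{p,q}$ be the bilinear interpolation of $X$ on the grid $\mathcal D_p\times\mathcal D_q$.

**Theorem 2.** *Let $X$ be a centered Gaussian sheet with*

$$\mathbb E\big(X^i[I\times J]\,X^j[I'\times J']\big)=\delta_{ij}\,\Gamma_1(I,I')\,\Gamma_2(J,J'),$$

*where $\Gamma_1,\Gamma_2$ are increment covariances of one-parameter processes. Suppose that for some $\gamma\in(\alpha,1/2]$ and all links $e$,*

$$\sum_{K,K'\in e}\Gamma_\nu(K,K')^2\le c\,h_e^{4\gamma}N_e,\qquad \nu=1,2. \tag{2}$$

*Then $\|X\|_\alpha$ has moments of all orders, and $\varrho_\alpha(X^{p,q},X)\to0$ almost surely as $p,q\to\infty$.*

*The hypothesis holds for the fractional Brownian sheet with $H_1,H_2>\alpha$. In that case the sheets obtained by convolving $\partial_s\partial_tX$ with a product mollifier also converge to $X$ for $\varrho_\alpha$, in probability.*

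Thus, whenever $H_1,H_2>1/3$, equation (1) is locally well posed outside a null set independent of $\sigma$ and $\phi$. Its solution is the limit of classical solutions, with no renormalization.

Now let $W$ be white noise on the square and let $D$ be a Borel set. Define $X_D=(X^0,X^1)$ on rectangles $P$ by $X^0[P]=|P\cap D|$ and $X^1[P]=W(P\cap D)$.

**Theorem 3.** *(a) Almost surely $X_D\in\mathscr R^\alpha$. Moreover $\|X_D\|_\alpha\to0$ in probability as $|D|\to0$.*

*(b) Let $21/43<\alpha<1/2$, $b,\sigma\in C_b^6(\mathbb R)$ and $\phi_1,\phi_2\in C^1$. Almost surely, the solution of (1) driven by $X_D$ with coefficients $(b,\sigma)$ exists on the whole square. It equals the solution of the Itô equation*

$$U(s,t)=\phi(s,t)+\int_0^s\!\!\int_0^t1_D\Big(\big(b+\tfrac14\sigma'\sigma\big)(U)\,ds'dt'+\sigma(U)\,dW\Big). \tag{3}$$

*For almost every $\omega$ and every sequence $(\tilde X_m,\tilde\phi_m)\to(X_D(\omega),\phi)$, the corresponding solutions are global for large $m$ and converge to $U(\omega)$ in $\mathcal C^\alpha_1$.*

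**The wave equation.** Consider the Cauchy problem for

$$\partial_\tau^2y-\partial_x^2y=b(y)+\sigma(y)\,\xi,$$

with $\xi$ space-time white noise. Put $\tau=\ell(s+t-1)$ and $x=x_0+\ell(s-t)$. On the backward light cone with apex $(\ell,x_0)$, d'Alembert's formula is exactly (1). The driver is $X_D$ with $D=\{s+t\ge1\}$, the coefficients are $(\ell^2b,\ell\sigma/\sqrt2)$, and $\phi$ is the free wave.

To solve up to time $\ell\delta$, take $D=\{1\le s+t\le1+\delta\}$. By Theorem 3(a), $\|X_D\|_\alpha\to0$ almost surely along some sequence $\delta\to0$. Theorem 1(d) therefore gives pathwise local well-posedness, simultaneously for all $C^6$ coefficients and all $C^{2\alpha}$ free waves. Under the hypotheses of Theorem 3(b), the solution exists on the whole cone and is Walsh's solution with drift $b+\frac18\sigma'\sigma$.

**Scope.** For nonlinear $\sigma$ and fractional noise our result is local. We do not treat $H_\nu\le1/3$. Admissibility is a different condition from the one in [CG], and we make no claim about general rough sheets in their sense.

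### Method

To integrate in $s$, one expands the $s$-increments of $u$. These are rough integrals in $t$. Defining them requires the $t$-increments of $u$, which are rough integrals in $s$, and so on. Chains of every length appear, and the usual controlled expansion does not close.

We show that chains with at most two links control all chains when $\alpha>1/3$. We then take the *bipolar* of the set of chains with respect to the area pairing. This gives a Banach algebra of paths, depending on $X$, in which (1) becomes a one-parameter rough differential equation.

Building integrals from dyadic areas goes back to Lévy. Lemmas 2.2 and 3.3 are close in spirit to the commutator estimate of [GIP]. Section 5 uses Davie's notion of solution [Da] and Gubinelli's fixed point argument [Gu], with operator-valued drivers as in [GT].

## 2. Preliminaries

**Scalars.** To obtain the Lipschitz estimate, we allow the scalars in Sections 2–6 to be either $\mathbb R$ or the algebra $\mathbb K_\varepsilon=\mathbb R^2$. The latter has the componentwise product and the submultiplicative norm

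$$|(x,\tilde x)|=\max(|x|,|\tilde x|)+|x-\tilde x|/\varepsilon .$$

Functions act componentwise, so Taylor's formula with integral remainder holds in $\mathbb K_\varepsilon$. Also $|\varphi(x)|\lesssim\|\varphi\|_{C^1_b}(1+|x|)$. All constants below are independent of $\varepsilon$.

**Normalization.** In Sections 2–6 we assume that

$$\text{every entry of }\Pi_\alpha(X)\text{ has modulus at most }1/2. \tag{4}$$

In Theorem 1 we arrange this by replacing $(X,\sigma)$ with $(X/4M,\,4M\sigma)$. The entries are then at most $1/4$.

**Notation.** Let $|f|_\alpha$ be the maximum of $|f(0)|$ and $\sup_J|f[J]|/|J|^\alpha$, with $J$ dyadic. This is equivalent to the usual Hölder norm. Put

$$v(e)=h_e^{2\alpha}N_e^{2/3}=|I|^{2/3}2^{-\kappa p}\qquad\text{for }e=(I,p).$$

Since $N_e\le1/h_e$ and $\alpha>1/3$,

$$w(e)\le v(e),\qquad N_eh_e^{3\alpha}\le v(e). \tag{5}$$

**Lemma 2.1.** *Let $f,g$ be paths in Banach spaces with a bounded bilinear product. Suppose that $\|f[I]g[J]\|\le c|I|^\alpha|J|^\alpha$ for all intervals, and $\sum_p\|a_{(I,p)}(f,g)\|\le c|I|^{2\alpha}$ for dyadic $I$. Then the dyadic trapezoidal sums converge and define a path $\int_0^\cdot f\,dg$. For dyadic $I$,*

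$$\int_If\,dg=f(\underline I)g[I]+\tfrac12f[I]g[I]+\tfrac12\sum_pa_{(I,p)}(f,g). \tag{6}$$

*For every interval $I$, $\|\int_If\,dg-f(\underline I)g[I]\|\lesssim c|I|^{2\alpha}$.*

*Proof.* Refining the trapezoidal sum on $I$ from level $p$ to level $p+1$ changes it by $\frac12a_{(I,p)}(f,g)$. This gives (6), additivity, and the estimate for dyadic $I$.

An interval $I$ with dyadic rational endpoints is a union of dyadic intervals $J$, at most two of each length. Summing the dyadic estimates and the terms $(f(\underline J)-f(\underline I))g[J]$ gives the bound for $I$. Extend by continuity. ∎

**Lemma 2.2.** *Let $e=(I,p)$, and let $c_K$, $K\in e$, be Banach-valued paths on $I$. Suppose that $\|\sum_{K\in e'}c_K\|_{C^\alpha(I)}\le c\,v(e')$ for every link $e'=(I',p)$ with $I'\subset I$. Then $\|\sum_{K\in e}c_K(\underline K)\|\lesssim c\,v(e)$.*

*Proof.* For $1\le2^m\le N_e$, split $I$ into $2^m$ equal intervals $I'$ and put $\Sigma_m=\sum_{I'}\sum_{K\in(I',p)}c_K(\underline{I'})$. The last $\Sigma_m$ is the sum to be estimated. We have $\|\Sigma_0\|\le c\,v(e)$ and

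$$\|\Sigma_m-\Sigma_{m-1}\|\le2^m\,2^{-m\alpha}\,2^{-2m/3}\,c\,v(e).$$

This is summable because $\alpha>1/3$. ∎

## 3. The Banach algebras of a sheet

**Lemma 3.1.** *For a chain with any number $k$ of links, and for dyadic $J$,*

$$|z_k[J]|\le|I|^\alpha\,v(e_1)\cdots v(e_k)\,|J|^\alpha .$$

*Proof.* To *cut* the link $e_j$ means to substitute

$$z_j=\sum_{K\in e_j}\big(z_{j-1}[K^-]\,\Delta_{K^+}X^{i_j}-z_{j-1}[K^+]\,\Delta_{K^-}X^{i_j}\big).$$

This writes $z_k[J]$ as a sum of $2N_{e_j}$ products of increments of two shorter chains.

Choose a residue $r$ modulo 3 such that $\prod_{j\equiv r}N_{e_j}\le\prod_jN_{e_j}^{1/3}$. Cut every link with $j\equiv r$. All the resulting pieces have at most two links, so (4) applies to them. If there are $m$ cuts, then

$$|z_k[J]|\le2^{-m-1}|I|^\alpha|J|^\alpha\prod_{j\not\equiv r}w(e_j)\prod_{j\equiv r}2N_{e_j}h_{e_j}^{2\alpha}\le|I|^\alpha|J|^\alpha\prod_jw(e_j)\prod_{j\equiv r}N_{e_j}^{1/2}.$$

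The last product is at most $\prod_jN_{e_j}^{1/6}$, and $w(e)N_e^{1/6}=v(e)$. ∎

Let $Z$ be the set of all normalized chains $z_k/(|I|^\alpha v(e_1)\cdots v(e_k))$. Each is labelled as a path in $s$ or a path in $t$. Write $\langle y,z\rangle_e=a_e(y,z)/v(e)$. For a set $\mathcal S$ of labelled paths, define

$$\|f\|_{\mathcal S}=\max\Big(|f|_\alpha,\ \sup_{z,e}|\langle z,f\rangle_e|\Big),\qquad\mathcal S^\circ=\{f:\|f\|_{\mathcal S}\le1\}.$$

The supremum runs over all links and all $z\in\mathcal S$ in the same variable as $f$.

**Definition.** Put $\|f\|=\|f\|_{Z^\circ}$. Let $E_1$ and $E_2$ be the spaces of paths in $s$ and in $t$, respectively, with $\|f\|<\infty$. Their unit balls together form $Z^{\circ\circ}$.

This norm dominates $|\cdot|_\alpha$. It is a supremum of seminorms, each involving finitely many values of $f$. Hence it is lower semicontinuous under pointwise convergence, Minkowski's inequality holds for pointwise integrals, and $E_1,E_2$ are Banach spaces.

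**Proposition 3.2.** *Put $\mathcal L^i_ef=a_e(f,X^i)/v(e)$. For $f,g\in E_\nu$ and dyadic $I$,*

$$|a_e(f,g)|\le v(e)\|f\|\|g\|,\qquad\|\Delta_I^\nu X^i\|\le|I|^\alpha,\qquad\|\mathcal L_e^if\|\le\|f\|. \tag{7}$$

*Proof.* Let $y$ and $z$ be paths in different variables. Exchanging finite sums gives

$$(\mathcal L^i_ey)[J]=\langle y,\Delta_JX^i\rangle_e,\qquad\langle z,\mathcal L^i_ey\rangle_{e'}=\langle y,\mathcal L^i_{e'}z\rangle_e. \tag{8}$$

Call a set *stable* if it contains $Z$ and every $\mathcal L_e^i$ maps it into itself. The set $Z$ is stable by definition.

We first show that $Z\subset Z^\circ$. Lemma 3.1 gives $|z|_\alpha\le1$ for $z\in Z$. Let $y,z\in Z$ be paths in the same variable. By antisymmetry and the second identity in (8), we can move the links of $z$ over to $y$ one at a time. The first identity then gives $\langle y,z\rangle_e=\pm z'[J]/|J|^\alpha$, where $z'\in Z$ and $J$ is the start of $z$. This has modulus at most 1.

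Next let $\mathcal S$ be stable and $y\in\mathcal S^\circ$. The first identity in (8) gives $|\mathcal L^i_ey|_\alpha\le1$, because $\Delta_JX^i/|J|^\alpha\in\mathcal S$. The second gives $|\langle z,\mathcal L^i_ey\rangle_{e'}|\le1$ for $z\in\mathcal S$. Thus every $\mathcal L^i_e$ preserves $\mathcal S^\circ$.

Taking $\mathcal S=Z$ shows that $Z^\circ$ is stable. Taking $\mathcal S=Z^\circ$ then gives the third inequality in (7). Antisymmetry gives $Z\subset Z^{\circ\circ}$, and hence the second. Finally $Z\subset Z^\circ$ implies $Z^{\circ\circ}\subset Z^\circ$, which gives the first. ∎

By dyadic decomposition and lower semicontinuity, $\|\Delta_I^\nu X^i\|\lesssim|I|^\alpha$ for all intervals $I$. From now on $E=E_2$.

**Lemma 3.3.** *Let $Y:[0,1]\to E$ have $C^\alpha$ norm at most $c$. Let $\psi$ be a path with $|\psi(0)|\le c$ and*

$$|\psi[J]-Y(\underline J)[J]|\le c|J|^{2\alpha}\quad\text{for dyadic }J.$$

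*Then $\|\psi\|\lesssim c$.*

*Proof.* Clearly $|\psi|_\alpha\lesssim c$. Also $\psi[K^\pm]=Y(\underline K)[K^\pm]+O(c|K|^{2\alpha})$. So for $z\in Z^\circ$,

$$a_e(z,\psi)=\sum_{K\in e}a_K(z,Y(\underline K))+O(cN_eh_e^{3\alpha}).$$

By the definition of the norm, $t\mapsto a_{e'}(z,Y(t))$ has $C^\alpha$ norm at most $c\,v(e')$ for every link $e'$. Apply Lemma 2.2 and (5). ∎

Applying the lemma with $Y(t)$ equal to $0$, to $f(t)g+g(t)f$, and to $\varphi'(f(t))f$, we obtain

$$\|f\|\lesssim\|f\|_{C^{2\alpha}},\qquad\|fg\|\lesssim\|f\|\|g\|,\qquad\|\varphi(f)\|\lesssim\|\varphi\|_{C^3_b}(1+\|f\|)^3. \tag{9}$$

The last estimate allows $f\in E^n$. It uses the elementary bound $|\varphi(f)|_\alpha\lesssim\|\varphi\|_{C_b^2}(1+|f|_\alpha)^2$, applied to $\varphi'$.

We also need an intermediate size. Put

$$\vartheta=3(1-2\alpha)\in(0,1),\qquad\|f\|_*=|f|_\alpha^{1-\vartheta}\|f\|^\vartheta .$$

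Then $|f|_\alpha\le\|f\|_*\le\|f\|$ and $\|fg\|_*\lesssim\|f\|_*\|g\|_*$. Splitting the sum at $N_e=(\|f\|/|f|_\alpha)^3$ gives, for fixed dyadic $I$,

$$\sum_{e=(I,p)}\min\big(N_eh_e^{2\alpha}|f|_\alpha,\ v(e)\|f\|\big)\lesssim|I|^{2\alpha}\|f\|_*. \tag{10}$$

## 4. The sheet as an operator-valued rough path

**Lemma 4.1.** *Let $f\in E$.*

*(a) For every interval $I$, the path $B_I^if=\int_0^\cdot f\,d(\Delta^1_IX^i)$ satisfies $\|B^i_If\|\lesssim|I|^\alpha\|f\|_*$.*

*(b) The integral $\Phi(t)=\int_0^tf(r)\,d_rX^j(\cdot,r)$ exists in $E_1$. It satisfies $\Phi(t)[K]=(B_K^jf)(t)$ and, for every interval $J$,*

$$\|\Phi[J]-f(\underline J)\Delta^2_JX^j\|\lesssim|J|^{2\alpha}\|f\|_*. \tag{11}$$

*Proof.* (a) Let $x\in E$. By (7) and the trivial Hölder bound,

$$|a_e(f,x)|\lesssim\|x\|\min\big(N_eh_e^{2\alpha}|f|_\alpha,\ v(e)\|f\|\big).$$

Lemma 2.1 and (10) give $\int_Jf\,dx=f(\underline J)x[J]+O(|J|^{2\alpha}\|f\|_*\|x\|)$. Apply Lemma 3.3 with $Y(t)=f(t)x$ and $x=\Delta^1_IX^i$.

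(b) By the second and third inequalities in (7), the $E_1$ norm of $a_e(f,X^j)$ is bounded by a constant times the same minimum. Apply Lemma 2.1 and (10). The two sides of $\Phi(t)[K]=(B^j_Kf)(t)$ are defined by the same trapezoidal sums. ∎

For fixed $i,j$ and $f,g\in E$, define

$$\Theta^{ij}_{e,e'}(g,f)=\sum_{K\in e}\Big(a_{e'}(gB^j_{K^-}f,\Delta^1_{K^+}X^i)-a_{e'}(gB^j_{K^+}f,\Delta^1_{K^-}X^i)\Big),$$

$$\Omega^{ij}_e(g,f)=\sum_{K\in e}\Big(B^i_{K^+}(gB^j_{K^-}f)-B^i_{K^-}(gB^j_{K^+}f)\Big).$$

**Proposition 4.2.** *We have*

$$|\Theta^{ij}_{e,e'}(g,f)|\lesssim v(e)v(e')\|g\|\|f\|_*,\qquad\|\Omega^{ij}_e(g,f)\|\lesssim v(e)\|g\|_*\|f\|_*.$$

*Proof.* Take $\Phi$ from Lemma 4.1, and let $\mathcal L=\mathcal L^i_e$, a contraction from $E_1$ to $E$. Put

$$Y(t)=g(t)\,\mathcal L\Phi(t)\in E.$$

By (11), $\|Y\|_{C^\alpha([0,1];E)}\lesssim|g|_\alpha\|f\|_*$.

Let $(k_m,x_m)$ run over the pairs $(\pm gB^j_{K^\mp}f,\ \Delta^1_{K^\pm}X^i)$ with $K\in e$. Then

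$$v(e)Y(t)=\sum_mk_m(t)x_m,\qquad\Theta_{e,e'}=\sum_ma_{e'}(k_m,x_m),\qquad\Omega_e=\sum_m\int_0^\cdot k_m\,dx_m.$$

The increment $Y[L]$ is itself a path, so we may set $\theta_L=Y[L^-][L^+]-Y[L^+][L^-]$. The identities above and (6) give

$$\frac{\Theta_{e,e'}}{v(e)}=\sum_{L\in e'}\theta_L,\qquad\frac{\Omega_e[J]}{v(e)}=Y(\underline J)[J]+\tfrac12Y[J][J]+\tfrac12\sum_q\sum_{L\in(J,q)}\theta_L. \tag{12}$$

By (11), the following expansion holds in $E$:

$$Y[L^\pm]=g[L^\pm]\,\mathcal L\Phi(\underline L)+g(\underline L)f(\underline L)\,\mathcal L\Delta^2_{L^\pm}X^j+O\big(|g|_\alpha\|f\|_*|L|^{2\alpha}\big).$$

Hence $\theta_L=c_L(\underline L)+O(|g|_\alpha\|f\|_*|L|^{3\alpha})$, where

$$c_L(t)=a_L(g,\mathcal L\Phi(t))+g(t)f(t)\,A_{e,\{L\}}(X^j,X^i)/v(e).$$

Here $\{L\}$ is the link consisting of the single interval $L$. For any link $e'$,

$$\sum_{L\in e'}c_L(t)=a_{e'}(g,\mathcal L\Phi(t))+g(t)f(t)\,A_{e,e'}(X^j,X^i)/v(e).$$

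As a function of $t$, this has $C^\alpha$ norm $\lesssim v(e')\|g\|\|f\|_*$. We used (7) for the first term, and (4) and (5) for the second. Lemma 2.2 and (5) now give

$$\Big|\sum_{L\in e'}\theta_L\Big|\lesssim v(e')\|g\|\|f\|_*.$$

This is the first assertion.

The Hölder bound on $Y$ shows that the same sum is also $\lesssim N_{e'}h_{e'}^{2\alpha}|g|_\alpha\|f\|_*$. Insert the minimum of the two bounds in (12) and use (10). This yields

$$\Omega_e[J]/v(e)=Y(\underline J)[J]+O\big(|J|^{2\alpha}\|g\|_*\|f\|_*\big).$$

Lemma 3.3 gives the second assertion. ∎

Write $B_{ss'}=B_{[s,s']}$. Apply Lemma 2.1 to the $E$-valued path $r\mapsto gB^j_{0r}f$ and the operator-valued path $r\mapsto B^i_{0r}$, the product being evaluation. Their area on $e$ is $\Omega_e^{ij}(g,f)$, and $\sum_pv(I,p)\lesssim|I|^{2\alpha}$. We obtain bilinear maps

$$\mathbb B^{ij}_{ss'}(g,f)=\int_s^{s'}B^i_{dr}\big(gB^j_{sr}f\big)\in E$$

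which satisfy

$$\|\mathbb B^{ij}_{ss'}(g,f)\|\lesssim|s'-s|^{2\alpha}\|g\|_*\|f\|_*,\qquad(\mathbb B^{ij}_{ss'}-\mathbb B^{ij}_{sr}-\mathbb B^{ij}_{rs'})(g,f)=B^i_{rs'}(gB^j_{sr}f). \tag{13}$$

For dyadic $K$, formula (6) gives

$$\mathbb B^{ij}_K(g,f)=\tfrac12B_K^i(gB^j_Kf)+\tfrac12\sum_p\Omega^{ij}_{(K,p)}(g,f). \tag{14}$$

## 5. Proof of Theorem 1

Write $u_s=u(s,\cdot)$ and $u_{ss'}=u_{s'}-u_s$. Abbreviate

$$BF=\sum_iB^iF_i,\qquad\mathbb B(\sigma'(u),F)=\sum_{i,j,l}\mathbb B^{ij}(\partial_l\sigma_i(u),F_j^l),$$

and use the same convention for $\Theta$ and $\Omega$.

**Definition 5.1.** A *solution* of (1) on $[0,T]$ is a path $u\in C^\alpha([0,T];E^n)$ with $u_0=\phi_2$ such that, in $E^n$,

$$u_{ss'}=\phi_1(s')-\phi_1(s)+B_{ss'}\sigma(u_s)+\mathbb B_{ss'}(\sigma'(u_s),\sigma(u_s))+O(|s'-s|^{3\alpha}). \tag{15}$$

The space $E$ depends on $\alpha$ and on the normalizing constant $M$. If $X\in\mathscr R^\gamma$ for some $\gamma>\alpha$, the function $u$ in Theorem 1 depends on neither. Indeed, by parts (b), (c) and Lemma 7.1, it is the limit of the classical solutions driven by $X^{p,q}$.

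We use the sewing lemma [Gu; FH, Lemma 4.2] in the following form. Suppose $\Xi_{ss'}$ is continuous and Banach-valued, with $\|\Xi_{sr}+\Xi_{rs'}-\Xi_{ss'}\|\le c|s'-s|^\mu$ for $s\le r\le s'$ and some $\mu>1$. Then there is a unique path $\mathcal J\Xi$ starting at 0 whose increments are $\Xi_{ss'}+O(|s'-s|^\mu)$. The implied constant is at most $C_\mu c$.

### Existence and uniqueness

We allow any initial value $u_0\in E^n$, so that the argument can be restarted at any time. Fix $\beta\in(1/3,\alpha)$. Let $[\cdot]_\mu$ denote Hölder seminorms on $[0,T]$ with respect to the norm of $E$.

Consider pairs $(u,F)$ with initial value $(u_0,\sigma(u_0))$, and put $R_{ss'}=u_{ss'}-B_{ss'}F_s$. Let $\mathcal B$ be the set of pairs with

$$[F]_\beta+[R]_{2\beta}\le1+c_\phi,$$

where $c_\phi=[\phi_1]_{2\alpha}$. This set is nonempty, and it is complete for the distance $[F-\bar F]_\beta+[R-\bar R]_{2\beta}$. On $\mathcal B$ we have $[u]_\beta\le CT^{\alpha-\beta}$. Likewise $[u-\bar u]_\beta$ is at most $CT^{\alpha-\beta}$ times the distance.

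Set $\Xi_{ss'}=B_{ss'}\sigma(u_s)+\mathbb B_{ss'}(\sigma'(u_s),F_s)$. By (13),

$$\begin{aligned}\Xi_{sr}+\Xi_{rs'}-\Xi_{ss'}={}&B_{rs'}\big(\sigma(u_r)-\sigma(u_s)-\sigma'(u_s)u_{sr}+\sigma'(u_s)R_{sr}\big)\\&+\mathbb B_{rs'}(\sigma'(u_r),F_r)-\mathbb B_{rs'}(\sigma'(u_s),F_s).\end{aligned} \tag{16}$$

By (9) and a cutoff, the derivatives of $\sigma$ of order at most three map bounded subsets of $E^n$ to bounded sets. Taylor's formula in the algebra $E$ therefore bounds (16) by $C|s'-s|^{\alpha+2\beta}$. For the difference of two pairs, it gives the same bound multiplied by their distance.

Define

$$\mathcal M(u,F)=\big(u_0+\phi_1+\mathcal J\Xi,\ \sigma(u)\big).$$

The remainder of this pair is

$$\phi_1(s')-\phi_1(s)+\mathbb B_{ss'}(\sigma'(u_s),F_s)+O(|s'-s|^{\alpha+2\beta}).$$

Thus the size of $\mathcal M(u,F)$ is at most $c_\phi+CT^{\alpha-\beta}$, and the Lipschitz constant of $\mathcal M$ on $\mathcal B$ is at most $CT^{\alpha-\beta}$. Here $C$ depends only on $\alpha,\beta,\sigma,\|u_0\|$ and $c_\phi$. For small $T$ there is a unique fixed point.

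At the fixed point, $u$ and $F=\sigma(u)$ are $\alpha$-Hölder and $R_{ss'}=O(|s'-s|^{2\alpha})$. So (16) is $O(|s'-s|^{3\alpha})$, and (15) follows, with uniform constants. Conversely, any solution gives a fixed point in $\mathcal B$ on a sufficiently short interval. Restarting proves uniqueness on any interval. This proves (a).

If $\sigma$ is affine, then $\mathcal M$ is affine on the whole space of pairs, and its Lipschitz constant does not depend on $u_0$. Finitely many steps reach $T=1$. If $\sigma$ is replaced by $\eta\sigma$ with $\eta\le1$, both terms $CT^{\alpha-\beta}$ in the estimates for $\mathcal M$ acquire a factor $\eta$. Our normalization has $\eta=4M$. This proves (d).

### The Lipschitz estimate

After normalization, the entries of $X$ and $\tilde X$ are at most $1/4$. Put $\varepsilon=4\varrho_\alpha(X,\tilde X)+\|\phi-\tilde\phi\|$, which we may assume positive. The $\mathbb K_\varepsilon$-valued sheet $\hat X=(X,\tilde X)$ satisfies (4). The norm of $\hat\phi=(\phi,\tilde\phi)$ is bounded in terms of $M'$.

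The argument above gives a solution $\hat u$ over $\mathbb K_\varepsilon$. Its norm and its time of existence are controlled independently of $\varepsilon$, including in the cases of (d). So its two components differ by at most $C\varepsilon$ in $\mathcal C^\alpha_T$.

It remains to identify these components with $u$ and $\tilde u$. Let $\pi$ be the first projection, and let $\iota=(\varepsilon/(1+\varepsilon),0)$, so that $|\iota x|=|\pi x|$ for $x\in\mathbb K_\varepsilon$. Chains of $\hat X$ project to chains of $X$. Hence $z\in Z(X)^\circ$ implies $\iota z\in Z(\hat X)^\circ$. It follows that

$$|\langle z,\pi f\rangle_e|=|\langle\iota z,f\rangle_e|\le\|f\|_{E(\hat X)}.$$

Thus $\pi$ is a contraction from $E(\hat X)$ to $E(X)$. It commutes with $B$ and $\mathbb B$, which are defined by trapezoidal sums. So $\pi\hat u$ is a solution for $(X,\phi)$, and it equals $u$ by uniqueness. The second component is treated in the same way. This proves (b).

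### Riemann sums

Put $G=\sigma(u)$, $e=(I,p)$ and $e'=(J,q)$. For $K\in e$ we have, in $E$,

$$G[K^\pm]=\sigma'(u_{\underline K})B_{K^\pm}\sigma(u_{\underline K})+O(|K|^{2\alpha}). \tag{17}$$

As $q\to\infty$, the sum $S_{p,q}$ tends to

$$S_{p,\infty}=\sum_{K\in e}\big(B_K(G_{\underline K}+\tfrac12G[K])\big)[J].$$

By (14), (15) and (17),

$$u[I\times J]-S_{p,\infty}=\tfrac12\sum_{K\in e}\sum_{p'\ge p}\Omega_{(K,p')}\big(\sigma'(u_{\underline K}),\sigma(u_{\underline K})\big)[J]+O(N_eh_e^{3\alpha}).$$

This is $O(v(e))$ by Proposition 4.2 and Lemma 2.2, since $\sum_{p'\ge p}v(I',p')\lesssim v(I',p)$.

Next, $S_{p+1,q+1}-S_{p+1,q}-S_{p,q+1}+S_{p,q}=\frac14\sum_iA_{e,e'}(G_i,X^i)$. By (17) and (7), this equals

$$\tfrac14\sum_{K\in e}\Theta_{\{K\},e'}\big(\sigma'(u_{\underline K}),\sigma(u_{\underline K})\big)+O\big(N_eh_e^{3\alpha}v(e')\big).$$

Proposition 4.2 and Lemma 2.2 bound it by $Cv(e)v(e')$. When $2^{-p}=|I|$, (7) gives $S_{p,q+1}-S_{p,q}=O(v(e'))$. Summing over $p$ gives that bound for every $p$. Hence $|S_{p,q}-S_{p,\infty}|\le C2^{-\kappa q}$, which proves the estimate in (c).

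Evaluating (15) at $t=0$ shows that $u=\phi$ on both axes. If $\partial_s\partial_tX$ is bounded, the sums $S_{p,q}$ converge to the Lebesgue integral, so $u$ is the classical solution. ∎

## 6. A continuation criterion

For $\alpha$ near $1/2$, a solution continues as long as its ordinary Hölder norm stays bounded.

**Proposition 6.1.** *Let $\alpha>21/43$ and $\sigma\in C_b^6$. For each $Q$ there are $\delta>0$ and $C$, depending only on $Q,\alpha,\sigma$, with the following property. If $\|\phi\|\le Q$ and $u$ is a solution on $[0,T]$ with $\|u\|_{\mathcal C_T^\alpha}\le Q$, then $u$ extends to $[0,(T+\delta)\wedge1]$. The extension has $C^\alpha(E^n)$ norm at most $C$.*

*Proof.* Let $\Lambda=1+\|u\|_{C^\alpha([0,T];E^n)}$. By the local theory, it suffices to bound $\Lambda$.

We have $\|u_{sr}\|_*\le C\Lambda^\vartheta|r-s|^\alpha$. By (9), each of $\sigma,\sigma',\sigma''$, evaluated or averaged on the segment from $u_s$ to $u_r$, has $\|\cdot\|_*\le C\Lambda^{3\vartheta}$.

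Let $R_{ss'}=u_{ss'}-B_{ss'}\sigma(u_s)$. For $h\le1$, let $\rho<\infty$ be the supremum of $\|R_{ss'}\|/|s'-s|^{2\alpha}$ over $|s'-s|\le h$. By Lemma 4.1 and (13), expression (16) with $F=\sigma(u)$ has norm at most

$$C\Lambda^{7\vartheta}(1+\rho)|s'-s|^{3\alpha}\qquad(|s'-s|\le h).$$

The largest power of $\Lambda$ comes from the $\mathbb B$ terms, which contain two coefficients and one increment of $u$. The sewing lemma gives $\rho\le C\Lambda^{7\vartheta}(1+h^\alpha\rho)$.

Choose $h^\alpha=(2C\Lambda^{7\vartheta})^{-1}$. Then $\rho\lesssim\Lambda^{7\vartheta}$, and so $\|u_{ss'}\|\lesssim\Lambda^{7\vartheta}|s'-s|^\alpha$ for $|s'-s|\le h$. Adding consecutive intervals gives

$$\Lambda\lesssim\Lambda^{7\vartheta}h^{\alpha-1}\lesssim\Lambda^{7\vartheta/\alpha}.$$

Since $7\vartheta=21(1-2\alpha)<\alpha$, this bounds $\Lambda$. ∎

## 7. Random sheets

We return to real scalars and drop the normalization (4). The definition of $\Pi_\gamma$ makes sense for $\gamma=1/2$ as well.

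Say that an entry has *level* $m$ if the smallest of the lengths $|I|,|J|,h_e$ in its denominator is $2^{-m}$. There are at most $C2^{Cm}$ entries of level $m$. For $\alpha<\gamma$, at level $m$,

$$|\text{entry of }\Pi_\alpha|\le2^{-m(\gamma-\alpha)}\,|\text{corresponding entry of }\Pi_\gamma|. \tag{18}$$

**Lemma 7.1.**

*(a) If $|Y[P]|\le|P|$ for all rectangles $P$, then $\|(Y,X)\|_\alpha$ is bounded in terms of $\|X\|_\alpha$. In particular, sheets with bounded mixed derivative are admissible.*

*(b) $\|X^{p,q}\|_\alpha\le\|X\|_\alpha$.*

*(c) Let $\gamma>\alpha$. If $X_m\to X$ at dyadic points and $\|X_m\|_\gamma$ is bounded, then $\varrho_\alpha(X_m,X)\to0$. The same holds with boundedness and convergence in probability.*

*Proof.* (a) Cut every link adjacent to a factor $Y$, as in Lemma 3.1. Each cut contributes at most $2N_eh_e^{1+\alpha}\le2w(e)$. The same bound applies to both links of a double area involving $Y$.

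(b) Interpolate two paths linearly at level $p$. Then $a_e$ is unchanged if $h_e>2^{-p}$, and it vanishes otherwise. An increment over $I$ is unchanged if $|I|\ge2^{-p}$. Otherwise it becomes $|I|/|I'|$ times the increment over the ancestor $I'\in\mathcal D_p$. So every entry of $X^{p,q}$ is an entry of $X$ of the same degree, multiplied by a number in $[0,1]$.

(c) Each entry converges, and (18) controls the high levels uniformly. ∎

### Proof of Theorem 2

Let $\mathcal H_\nu$ be the Hilbert space generated by vectors $1_I$ with $\langle1_I,1_{I'}\rangle=\Gamma_\nu(I,I')$. A link in direction $\nu$ corresponds to the antisymmetric tensor

$$\mathbf a_e=\sum_{K\in e}\big(1_{K^-}\otimes1_{K^+}-1_{K^+}\otimes1_{K^-}\big).$$

By Cauchy–Schwarz and (2) at the next finer level, $\|\mathbf a_e\|_{\rm HS}\lesssim h_e^{2\gamma}N_e^{1/2}$. Also $\|1_I\|\lesssim|I|^\gamma$ for dyadic $I$.

Expand the $2r$-th moment of the numerator of an entry by Wick's formula. Each factor $X^i$ has one argument in each direction. Each argument belongs either to an end vector $1_I$ or to a tensor $\mathbf a_e$. Since the covariance factorizes, a nonzero contribution from a pairing is, up to sign, a product of terms

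$$\langle1_I,\mathbf a_{e_1}\cdots\mathbf a_{e_k}1_J\rangle\qquad\text{and}\qquad\operatorname{tr}(\mathbf a_{e_1}\cdots\mathbf a_{e_k}).$$

Every copy of a vector or tensor occurs exactly once in this product. A trace with $k=1$ vanishes by antisymmetry. Every other term is bounded by the product of the norms of its vectors and the Hilbert–Schmidt norms of its tensors.

There are at most $(6r-1)!!$ pairings. So the entries of $\Pi_\gamma(X)$ are uniformly bounded in $L^{2r}$. By (18),

$$\mathbb E\|\Pi_\alpha(X)\|_{\ell^\infty}^{2r}\le C_r\sum_m2^{Cm}\,2^{-2rm(\gamma-\alpha)}<\infty \tag{19}$$

for large $r$. The same holds with any exponent in $(\alpha,\gamma)$ in place of $\alpha$. Lemma 7.1(b) and (c) then give the convergence of $X^{p,q}$.

For fractional Brownian motion, let $K,K'$ be intervals of length $h\le1$ in a fixed bounded set, with left endpoints at distance $x$. If $\gamma\le\min(H,1/2)$, then

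$$|\Gamma(K,K')|\lesssim h^{2H}(1+x/h)^{2H-2}\lesssim h^{2\gamma}(1+x/h)^{-1}.$$

This gives (2), also when the two families of intervals are translated by bounded amounts.

Finally, extend the fractional sheet to $\mathbb R^2$ and convolve its mixed derivative with a product of smooth, compactly supported probability densities shrinking to the origin. The covariance still factorizes, and each factor is an average over such translations. By Jensen's inequality, (2) holds uniformly in the mollification. The mollified sheets converge pointwise, so Lemma 7.1(c) applies. ∎

### Proof of Theorem 3(a)

We claim that the second moment of each entry of $X^1$ is increasing in $D$.

The kernel of its highest Wiener chaos is the kernel for the full square multiplied by a tensor power of $1_D$. So that contribution is increasing in $D$.

Two factors joined by a link are integrals over rectangles with disjoint interiors, so their contraction vanishes. The only other contraction is between the first and third factors of a chain with two links. It has the form

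$$\sum\pm|P_1\cap P_3\cap D|\;W(P_2\cap D).$$

The middle rectangles $P_2=K^\pm\times L^\pm$ have disjoint interiors for distinct terms. So the variance is $\sum|P_1\cap P_3\cap D|^2\,|P_2\cap D|$, which is increasing in $D$. This proves the claim.

The full square satisfies (2) with $\gamma=1/2$. By Gaussian hypercontractivity, the entries of $\Pi_{1/2}(X^1)$ are therefore bounded in every $L^r$, uniformly in $D$. Thus (19) holds uniformly in $D$, for every exponent below $1/2$. Lemma 7.1(a) adds the component $X^0$, and Lemma 7.1(c) gives the convergence as $|D|\to0$. ∎

### Proof of Theorem 3(b)

We use the filtration generated by $W$ on $[0,s]\times[0,1]$. Equation (3) has bounded Lipschitz coefficients, so it has a unique adapted solution $U$ [Ca, Wa]. Burkholder's inequality gives $\|U[P]\|_{L^r}\le C_r|P|^{1/2}$. Kolmogorov's criterion for rectangular increments then gives $U\in\mathcal C_1^\alpha$ almost surely.

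**Step 1: a sequence of classical solutions converges to $U$.** Fix $q$. The classical equation driven by $X_D^{p,q}$ is an ordinary differential equation in $H^1(0,1)$, with forcing $\phi_1'$. Its vector fields are

$$f\mapsto2^q\int_0^\cdot1_L\,b(f),\qquad f\mapsto2^q\int_0^\cdot1_L\,\sigma(f),\qquad L\in\mathcal D_q,$$

and they are of class $C_b^3$. Its drivers are the dyadic linear interpolations of the Lipschitz paths $\Delta_L^2X^0$ and of the continuous martingales $\Delta^2_LX^1$. These martingales are independent, with brackets $\Delta^2_LX^0$.

We use the one-parameter Wong–Zakai theorem: for $C_b^3$ vector fields on a Hilbert space and finitely many continuous semimartingale drivers, these approximations converge in probability to the Stratonovich solution. See [FV, Ch. 14] for the drivers and [FH, Chs. 8–9] for the equation. Call the limit as $p\to\infty$ $U^q$.

Let $\mathsf E_q$ denote averaging in $t$ over the intervals of $\mathcal D_q$, and let $\mathsf A_qf(t)=2^q\int_{\underline L}^tf$ for $t\in L\in\mathcal D_q$. The Itô form of the equation for $U^q$ is $U^q=\Psi_q(U^q)$, where

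$$\begin{aligned}\Psi_q(V)(s,t)=\phi(s,t)&+\int_0^s\!\!\int_0^t(\mathsf E_q1_D)\Big(b(V)+\tfrac12\sigma'(V)\,\mathsf A_q\sigma(V)\Big)\\&+\int_0^s\!\!\int_0^11_D\,\mathsf E_q\big(1_{[0,t]}\sigma(V)\big)\,dW.\end{aligned}$$

We have $\eta_q:=\sup_{s,t}\mathbb E|\Psi_q(U)-U|^2\to0$. For the stochastic term, this follows from the Itô isometry and the continuity of $U$. For the drift, note that $\mathsf E_q1_D\to1_D$ in $L^2$, that $\mathsf A_q\sigma(U)-\sigma(U)\mathsf A_q1\to0$ uniformly, and that $\mathsf A_q1\to\frac12$ weakly. The integrands are bounded, so the drift integrals converge uniformly in $(s,t)$ and dominated convergence applies.

Put $m_q(s)=\sup_t\mathbb E|U^q-U|^2(s,t)$. The Itô isometry and Jensen's inequality give

$$m_q(s)\le2\eta_q+C\int_0^sm_q(r)\,dr,$$

with $C$ independent of $q$. Hence $m_q\to0$.

By a diagonal argument, there are deterministic $p_m,q_m\to\infty$ such that, almost surely, the classical solutions driven by $X_D^{p_m,q_m}$ converge to $U$ at all dyadic points. By part (a) and Lemma 7.1, these drivers converge to $X_D$ for $\varrho_\alpha$ almost surely.

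**Step 2: continuation.** Fix $\omega$ for which all the above holds, and normalize with some $M>\|X_D\|_\alpha$. Let $\mathsf P(T)$ be the following statement.

> The solution for $(X_D,\phi)$ exists on $[0,T]$ and equals $U$. For every sequence $(\tilde X_m,\tilde\phi_m)\to(X_D,\phi)$, the solutions $\tilde u_m$ exist on $[0,T]$ for large $m$ and converge to $U$ in $\mathcal C^\alpha_T$.

The statement $\mathsf P(0)$ is trivial. Assume $\mathsf P(T)$. Given a sequence, choose positive $\varepsilon_m\to0$ with

$$\varepsilon_m\ge4\varrho_\alpha(X_D,\tilde X_m)+\|\phi-\tilde\phi_m\|+\|U-\tilde u_m\|_{\mathcal C^\alpha_T}.$$

Consider the problem over $\mathbb K_{\varepsilon_m}$ with driver $(X_D,\tilde X_m)$ and data $(\phi,\tilde\phi_m)$. Wherever its solution exists in $[0,T]$, it equals $(U,\tilde u_m)$, by the projection argument of Section 5. For large $m$, its $\mathcal C^\alpha$ norm and the norm of its data are therefore at most a number $Q$ depending only on $\|U\|_{\mathcal C_1^\alpha}$ and $\|\phi\|$.

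Repeated use of Proposition 6.1 extends this solution to $T'=(T+\delta)\wedge1$, with a bound independent of $m$. Here $\delta$ depends on neither $T$ nor the sequence. The two components are solutions $u$ and $\tilde u_m$ on $[0,T']$, and

$$\|u-\tilde u_m\|_{\mathcal C^\alpha_{T'}}\le C\varepsilon_m\to0.$$

Applying this to the sequence from Step 1 shows that $u=U$ on $[0,T']$. So $\mathsf P(T')$ holds, and finitely many steps give $\mathsf P(1)$. ∎
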